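\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{tab}{Table}

\def\Real{\mathbb{R}}
\def\Co{\mathbb{C}}
\def\K{\mathbb{K}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\s{\mathfrak{s}}
\def\z{\mathfrak{z}}
\def\fk{\mathfrak{k}}
\def\fl{\mathfrak{l}}
\def\gl{\mathfrak{gl}}
\def\fsl{\mathfrak{sl}}
\def\so{\mathfrak{so}}
\def\fsp{\mathfrak{sp}}
\def\csp{\mathfrak{csp}}
\def\R{\mathcal{R}}
\def\cK{\mathcal{K}}
\def\cA{\mathcal{A}}
\def\eps{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{Completely reducible holonomy algebras\\ of torsion-free connections}
\author{Claude}
\date{Autonomous unpublished manuscript}
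\maketitle

\begin{abstract}
We classify the holonomy algebras of torsion-free affine connections with completely reducible holonomy representation. Such an algebra is a direct sum of irreducible holonomy algebras, of algebras from nine families that act on two irreducible summands, and of an algebra whose summands are glued only through their centres. In five of the nine families the two summands have different dimensions. Connections are constructed for all the algebras that are added to the irreducible list. As an application, we find all semi-simple holonomy algebras.

\medskip

{\bf Keywords:} holonomy algebra; torsion-free connection; completely reducible representation; first prolongation.

{\bf MSC:} 53C29; 53B05.
\end{abstract}

\section{Introduction}

Which linear Lie algebras are holonomy algebras of torsion-free connections? For irreducible representations this question was taken up by Berger \cite{Ber,Ber57}. After the discovery of the exotic holonomies \cite{Bry,CMS}, it was answered by Merkulov and Schwachh\"ofer \cite{MS}; see the survey \cite{Bry2}. In Riemannian geometry the irreducible case suffices, by the de~Rham theorem. For pseudo-Riemannian metrics with completely reducible holonomy, the theorem of Wu \cite{Wu} leaves one more case, that of two complementary isotropic subspaces \cite{BI}, \cite[Section 4]{Gal}.

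For a general torsion-free connection there is no de~Rham theorem. One simple ideal of the holonomy algebra may act on several irreducible summands, and the centre may act on all of them at once. The closest earlier work is that of Krantz \cite{Kr}, who specialised Berger's criteria to sums of two faithful representations, with attention to isomorphic or dual summands in small dimensions; see also \cite{BK}. To our knowledge no classification has been given, even for semi-simple holonomy algebras.

In this paper we solve the problem for all completely reducible representations, in every dimension (Theorem \ref{main}). A simple ideal acts on at most two irreducible summands, and the resulting pairs are listed in Table~\ref{table}. Besides the split analogues of the K\"ahler and quaternionic geometries, the table contains five families that we have not seen in the literature, for example $\gl(n,\Real)$ acting on $\odot^2\Real^n\oplus\Real^n$. We construct a connection for each algebra of the classification.

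The method comes from Galaev's classification of the holonomy algebras of Einstein pseudo-Riemannian manifolds \cite{Gal}. There the curvature is restricted to the irreducible constituents of the representation, and its trace on an isotropic constituent is recognised as the Ricci tensor. A non-zero trace puts the identity of the constituent into its algebra, which must then belong to a short known list, and the whole algebra is assembled from these pieces. We have neither a metric nor an Einstein equation, but the traces survive as closed $2$-forms. On most constituents they determine the mixed part of the curvature. They either become parallel, which returns us to Galaev's Einstein list, or they produce the new families and the gluing of the centres.

\section{Background}

Let $\nabla$ be a smooth torsion-free connection on a connected manifold $M$ of dimension $N$, with holonomy algebra $\h\subset\gl(N,\Real)$. By \emph{a holonomy algebra} we always mean an algebra obtained in this way. We may assume that $M$ is simply connected. Put $T=\Co^N$ and $\g=\h\otimes\Co$, and let
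$$\R(\g)=\{R\in\wedge^2T^*\otimes\g\mid R(X,Y)Z+R(Y,Z)X+R(Z,X)Y=0\}.$$
The curvature of $\nabla$ is a function on the holonomy bundle with values in $\R(\g)$. Hence a linear condition that holds on $\R(\g)$ holds also for the covariant derivatives of the curvature. By the Ambrose--Singer theorem \cite{AS}, the operators $R(X,Y)$ given by this function span $\g$. Invariant subspaces of $T$ are identified with parallel subbundles of $TM\otimes\Co$.

Suppose that $\h$ is completely reducible. Decompose $\Real^N$ into irreducible subspaces $U_a$. Each $U_a\otimes\Co$ is irreducible or is the sum of two conjugate irreducible subspaces. We get a decomposition
$$T=V_1\oplus\cdots\oplus V_k$$
into irreducible summands permuted by the conjugation. The algebra $\g$ is reductive, and its centre acts on each $V_i$ by scalars. Let $\p_i\subset\gl(V_i)$ be the image of $\g$, and let $\s_i=[\p_i,\p_i]$. If $\fk$ is a simple ideal of $\g$, then $V_i$ is a multiple of one irreducible $\fk$-module. If this module is non-trivial, then an element of $\g$ that annihilates $V_i$ has zero $\fk$-component.

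Separating the components of the Bianchi identity, we obtain for $R\in\R(\g)$
\begin{align}
R(V_i,V_j)V_l&=0, && l\ne i,\ l\neq j,\label{B1}\\
R(X,Z)X'&=R(X',Z)X, && X,X'\in V_i,\ Z\in V_j,\ j\ne i.\label{B2}
\end{align}
The case $i=j$ is included in \eqref{B1}. Identity \eqref{B2} says that $R(\cdot,Z)|_{V_i}$ lies in the first prolongation
$$\p_i^{(1)}=\{S:V_i\to\p_i\mid S(X)X'=S(X')X\};$$
compare \cite{BI,Gal,Kr}. The operators $R(X,Z)$ with $X$ and $Z$ in different summands will be called \emph{mixed}.

Define the $2$-forms
$$\rho_i(X,Y)=\tr\big(R(X,Y)|_{V_i}\big).$$
On $M$ the form $\rho_i$ is the curvature of the line bundle $\det V_i$, so it is closed. By \eqref{B2}, $\rho_i(X,Z)=\Ric(Z,X)$ for $X\in V_i$, $Z\in V_j$, $j\neq i$. This is the affine form of the trace identity of \cite[Section 4]{Gal}.

Below $\K$ stands for $\Real$ or $\Co$. A complex linear Lie algebra is also regarded as a real one acting on the underlying real space.

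\section{The case of irreducible algebras}\label{secirr}

The irreducible holonomy algebras are listed in \cite{MS} and, for symmetric spaces, in \cite{Ber57}. The only entries that our proof uses are $\fsl(n,\K)$, $n\geq2$, $\fsp(2m,\K)$ and $\csp(4,\K)$ in their standard representations.

Let $\fl=\fl_{-1}\oplus\fl_0\oplus\fl_1$ be a graded simple Lie algebra, real or complex. We say that $\fl_0\subset\gl(\fl_{-1})$ is \emph{of graded type}. The real algebras of graded type are those of \cite[Table~1]{Gal}.

We need the theorem of Cartan and Kobayashi--Nagano \cite{KN}, see also \cite{Bry}. An irreducible complex algebra $\p\subset\gl(V)$ with $\p^{(1)}\neq0$ is one of the following:
\begin{itemize}
\item $\gl(V)$, which is of graded type, or $\fsl(V)$;
\item $\fsp(V)$ or $\csp(V)$ with $\dim V\geq4$; here $\csp(V)^{(1)}=\fsp(V)^{(1)}$;
\item one of the remaining algebras of graded type, for which $\p^{(1)}=\fl_1\simeq V^*$.
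\end{itemize}
The algebras of the last item will be called \emph{of finite type}. They are
\begin{center}
$\s(\gl(E)\oplus\gl(F))$ on $\Hom(F,E)$, \ $\dim E,\dim F\geq2$;\\
$\gl(E)$ on $\odot^2E$, $\dim E\geq2$; \quad $\gl(E)$ on $\wedge^2E$, $\dim E\geq5$;\\
$\Co\oplus\so(m,\Co)$ on $\Co^m$, $m\geq5$; \quad $\Co\oplus\mathfrak{spin}(10,\Co)$ on $\Co^{16}$; \quad $\Co\oplus\mathfrak{e}_6$ on $\Co^{27}$.
\end{center}
Here $\s(\gl(E)\oplus\gl(F))$ consists of the pairs $(A,B)$ with $\tr A+\tr B=0$, acting by $X\mapsto AX-XB$. The module $\Co^6$ is $\wedge^2\Co^4$ for $\fsl(4,\Co)$, and $\Co^5$ is the primitive part $\wedge^2_0\Co^4$ for $\fsp(4,\Co)$.

Let $\p\subset\gl(V)$ be a complex algebra of graded type. Identify $\fl_1$ with $V^*$ so that the operators $S_\xi(X)=[\xi,X]$ satisfy
$$\tr S_\xi(X)=\xi(X),\qquad X\in V,\ \xi\in V^*.$$
Then $S_\xi\in\p^{(1)}$, and the operators $S_\xi(X)$ span $\p$. The map $S$ is determined by $\p$. So if $V$ has a real structure preserving $\p$, then the real form of $\p$ is again of graded type. Let $\fk\subset\p$ be a simple ideal with Killing form $\kappa$. The invariance of the Killing form of $\fl$ gives, for the $\fk$-component of $S_\xi(X)$,
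\begin{equation}\label{moment}
\kappa\big(S_\xi(X)_\fk,A\big)=c\,\xi(AX),\qquad A\in\fk,
\end{equation}
with a constant $c\neq0$. For $V=\Hom(F,E)$ and $\xi\in\Hom(E,F)$, the operator $S_\xi(X)$ is a fixed non-zero multiple of $(X\xi,-\xi X)$. For $\odot^2E$ and $\wedge^2E$ the same formula holds with $F=E^*$ and with symmetric or skew $X$, $\xi$.

\section{Some lemmas}

\begin{lem}\label{lemcomm}
Let $\fk$ be a simple complex Lie algebra, let $V$ be a multiple of an irreducible $\fk$-module $L$, and let $V'$ be a finite-dimensional $\fk$-module.

{\rm (a)} If $\dim L\geq2$, then a linear map $B:V\to\Hom_\fk(V,V')$ with $B(X)X'=B(X')X$ is zero.

{\rm (b)} If $\dim L\geq3$, then a linear map $C:\wedge^2V\to\Hom_\fk(V,V)$ satisfying the Bianchi identity is zero.
\end{lem}

\emph{Proof.} Write $V=L\otimes F$. A $\fk$-homomorphism $V\to V'$ has the form $\id_L\otimes b$ and takes values in the isotypic component $L\otimes F'$ of $V'$. Let $X=e\otimes f$ and $X'=e'\otimes f'$ with $e,e'$ independent. Then $B(X)X'\in e'\otimes F'$ and $B(X')X\in e\otimes F'$, so both vanish. Since $f'$ is arbitrary, $B(X)=0$. For (b), use three independent vectors of $L$ in the same way. $\Box$

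\begin{lem}\label{lemcsp}
If $\dim W\geq6$, then every $R\in\R(\csp(W))$ takes values in $\fsp(W)$.
\end{lem}

\emph{Proof.} Let $\varpi$ be the symplectic form, and write $R(X,Y)\cdot\varpi=\rho(X,Y)\varpi$. Alternation over all four arguments and the Bianchi identity give $\rho\wedge\varpi=0$. In dimension at least $6$ this implies $\rho=0$. $\Box$

\medskip

Let $W$ be the sum of some of the $V_i$, and let $W'$ be the sum of the others. We call $W$ \emph{autonomous} if $R(W,W')W=0$ for all $R\in\R(\g)$. Put $\g_W=\g\cap\gl(W)$.

\begin{lem}\label{lemaut}
If $W$ is autonomous, then $\g=\g_W\oplus\g_{W'}$, and $\g_W$ is spanned by the operators $R(W,W)$. If in addition $W=U\otimes\Co$ for a real subspace $U$, then $\h\cap\gl(U)\subset\gl(U)$ is a holonomy algebra.
\end{lem}

\emph{Proof.} By \eqref{B1} and the assumption, $R(W,W)$ annihilates $W'$, while $R(W,W')$ and $R(W',W')$ annihilate $W$. This proves the first statement.

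For the second one we may assume that $m=\dim U\geq2$, since otherwise $\g_W=0$. Write $W'=U'\otimes\Co$. There is a smooth path $\gamma$ such that the operators $R(U,U)$ at finitely many of its points, transported back along $\gamma$, span $\h\cap\gl(U)$. To get it, run along finitely many paths and back. This property is stable under $C^1$-small perturbations. As $U'$ has codimension at least $2$, we may assume that $\dot\gamma$ never lies in $U'$.

Thicken $\gamma$ to an immersion $\iota:B\to M$ of an $m$-dimensional ball transversal to $U'$. The parallel projection $\pi:TM\to U$ identifies $TB$ with $\iota^*U$. Viewed as a $U$-valued $1$-form, $\pi$ is $d^\nabla$-closed, so the induced connection on $B$ is torsion-free. Its curvature is $R(\pi\,\cdot,\pi\,\cdot)|_U$. Hence its holonomy algebra is $\h\cap\gl(U)$. $\Box$

\medskip

Two different summands are called \emph{linked} if some simple ideal of $\g$ acts non-trivially on both.

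\begin{lem}\label{lemlink}
Let $V_1$ and $V_2$ be linked by a simple ideal $\fk$. Then some operator $R(V_1,V_2)$ of the connection has a non-zero $\fk$-component, and $\p_1^{(1)}\neq0$, $\p_2^{(1)}\neq0$. The sum $V_1\oplus V_2$ is autonomous, and neither summand is linked to a third one.
\end{lem}

\emph{Proof.} Some curvature operator $R(X,Z)$, with $X\in V_i$ and $Z\in V_j$, has a non-zero $\fk$-component. It acts non-trivially on both $V_1$ and $V_2$, so $\{i,j\}=\{1,2\}$ by \eqref{B1}. By \eqref{B2}, both prolongations are non-zero.

Let $Y\in V_l$, $l>2$, and $R\in\R(\g)$. For $X\in V_1$ the operator $R(X,Y)$ annihilates $V_2$, so it commutes with $\fk$. By \eqref{B2} and Lemma \ref{lemcomm}(a), it annihilates $V_1$ as well. The same holds with $V_1$ and $V_2$ interchanged, so $V_1\oplus V_2$ is autonomous. By the first paragraph, a link between $V_1$ and $V_l$ would give $R(V_1,V_l)V_1\neq0$, and similarly for $V_2$. $\Box$

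\medskip

For a linked pair we denote by $\alpha$ and $\beta$ the restrictions of $\rho_1$ and $\rho_2$ to $V_1\times V_2$. The next lemma recognises the Einstein case.

\begin{lem}\label{lemEin}
Let $V_1$ and $V_2$ be linked by $\fk$, and let $\p_1$ be of finite type. Suppose that there is a constant $c\neq0$ such that, for all $R\in\R(\g)$, the form $\alpha$ is $\fk$-invariant and $\beta=c\,\alpha$. Then $V_2\simeq V_1^*$ as $\g$-modules.
\end{lem}

\emph{Proof.} We show that the tensor field $\alpha$ is parallel. Let $X\in V_1$ and $Z,Z'\in V_2$. The form $\rho_1$ is closed and vanishes on $V_2\times V_2$. Hence
$$(\nabla_Z\alpha)(X,Z')=(\nabla_{Z'}\alpha)(X,Z).$$
Each $\nabla_Z\alpha$ is a $\fk$-homomorphism $V_2\to V_1^*$, so $\nabla_Z\alpha=0$ by Lemma \ref{lemcomm}(a). The same argument for $\rho_2$ gives $\nabla_X\beta=0$, that is, $\nabla_X\alpha=0$. If $Y$ lies in another summand, then $\rho_1(Y,\cdot)=0$ by \eqref{B1} and Lemma \ref{lemlink}, and $d\rho_1=0$ gives $\nabla_Y\alpha=0$.

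Since $\p_1$ is of finite type, $R(X,Z)|_{V_1}=S_{\alpha(\cdot,Z)}(X)$. So $\alpha\neq0$ by Lemma \ref{lemlink}. Thus $\alpha$ is a non-zero $\g$-invariant pairing of two irreducible modules. $\Box$

\section{The case of two linked summands}\label{seclink}

In the following table $E$ and $F$ are $\K$-vector spaces of dimension at least $2$.

\begin{tab}\label{table} Algebras with two linked summands

\medskip
{\rm
\begin{tabular}{|c|c|c|c|}\hline
 & algebra & module & restriction\\ \hline
1 & $\p\subset\gl(V)$ of graded type & $V\oplus V^*$ & $\dim_\K V\geq2$\\
2 & $\fsl(E)$ & $E\oplus E^*$ & $\dim E\geq3$\\
3 & $\fsp(E)$ & $E\oplus E$ & $\dim E\geq4$\\
4 & $\fsl(E)\oplus\z$ & $E\oplus E$ & $\z\subset\K^2$ any subspace\\ \hline
5 & $\s(\gl(E)\oplus\gl(F))$ & $\Hom(F,E)\oplus E$ & \\
6 & $\gl(E)$ & $\odot^2E\oplus E$ & \\
7 & $\gl(E)$ & $\odot^2E^*\oplus(E\otimes(\det E)^{1/2})$ & \\
8 & $\gl(E)\oplus\gl(F)$ & $\Hom(F,E)\oplus E$ & $\dim E=2$\\
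9 & $\gl(E)\oplus\K$ & $\odot^2E\oplus E$ & $\dim E=2$\\ \hline
\end{tabular}}
\end{tab}

In row 4, $(z_1,z_2)\in\K^2$ acts on the two summands by the scalars $z_1$ and $z_2$. In row 7, $A\in\gl(E)$ acts on the second summand as $A+\frac12(\tr A)\id$. In row 9, $\K$ acts by scalars on the second summand only.

\begin{prop}\label{proplink}
If $V_1$ and $V_2$ are linked and $W=V_1\oplus V_2$, then $\g_W\subset\gl(W)$ is an algebra from Table \ref{table} with $\K=\Co$.
\end{prop}

{\bf Proof.} Let $\fk$ be a simple ideal that links the summands. Throughout, $X\in V_1$ and $Z,Z'\in V_2$. By Lemma \ref{lemlink}, both $\p_1$ and $\p_2$ are in the list of Section \ref{secirr}. The operators $R(V_1,V_1)$ annihilate $V_2$, so they commute with $\fk$. By Lemma \ref{lemcomm}(b),
\begin{equation}\label{pure}
R(V_i,V_i)=0\quad\text{if the irreducible $\fk$-module in $V_i$ has dimension $\geq3$}
\end{equation}
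for $i=1$, and likewise for $i=2$.

\medskip
{\bf 1. Neither $\p_1$ nor $\p_2$ is of finite type.} Put $E=V_1$. Then $\s_1=\s_2=\fk$ is $\fsl(E)$ or $\fsp(E)$, and $V_2$ is isomorphic to $E$ or $E^*$ as a $\fk$-module.

If $\fk=\fsl(E)$ and $V_2\simeq E$, we are in row 4; this covers $\dim E=2$. If $\fk=\fsl(E)$, $V_2\simeq E^*$ and $\dim E\geq3$, then $\g_W\subset\csp(W)$. Lemma \ref{lemcsp} gives $\g_W\subset\fsp(W)$, so $\g_W$ is $\gl(E)$ or $\fsl(E)$, as in rows 1 and 2. Finally, let $\fk=\fsp(E)$ and $\dim E\geq4$. The mixed operators are trace-free on both summands because $\csp^{(1)}=\fsp^{(1)}$. With \eqref{pure} this gives row 3.

\medskip
{\bf 2. Both $\p_1$ and $\p_2$ are of finite type.} Now
$$R(X,Z)|_{V_1}=S_{\alpha(\cdot,Z)}(X),\qquad R(X,Z)|_{V_2}=S_{\beta(X,\cdot)}(Z).$$
The two operators have the same $\fk$-component. By \eqref{moment}, there is a fixed non-zero multiple $\gamma$ of $\beta$ such that
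\begin{equation}\label{ag}
\alpha(AX,Z)=\gamma(X,AZ),\qquad A\in\fk.
\end{equation}
We claim that every solution of \eqref{ag} has $\alpha=-\gamma$.

The solutions $(\alpha,\gamma)$ form a $\fk$-module. So we may assume that $\alpha$ and $\gamma$ lie in one isotypic component of $V_1^*\otimes V_2^*$. Let $\{A_b\}$ be a $\kappa$-orthonormal basis of $\fk$, and let $C_1\neq0$, $C_2$ and $C$ be the eigenvalues of the Casimir operator on $V_1$, on $V_2$ and on this component. Then \eqref{ag} gives
$$C_1\alpha(X,Z)=\sum_b\gamma(A_bX,A_bZ)=\tfrac12(C-C_1-C_2)\,\gamma(X,Z).$$
Thus $\alpha=r\gamma$ for a number $r$, and $\gamma(X,AZ)=r\gamma(AX,Z)$. Applying the last equality twice, we find
$$r\gamma([A,B]X,Z)=\gamma(X,[A,B]Z)=-r^2\gamma([A,B]X,Z).$$
We have $[\fk,\fk]=\fk$ and $\fk V_i=V_i$. So either $\gamma=0$, or $r\in\{0,-1\}$; and $r=0$ also forces $\gamma=0$. The claim follows.

With $\gamma=-\alpha$, equation \eqref{ag} says that $\alpha$ is $\fk$-invariant. By Lemma \ref{lemEin}, $V_2\simeq V_1^*$, and we obtain row 1.

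\medskip
{\bf 3. The algebra $\p_1$ is of finite type and $\p_2$ is not.} Put $E=V_2$ and $n=\dim E$. Then $\fk=\s_2$ is $\fsl(E)$ or $\fsp(E)$. Write $\xi_Z=\alpha(\cdot,Z)$, so that $R(X,Z)|_{V_1}=S_{\xi_Z}(X)$. This determines the $\fk$-component of $R(X,Z)$. The scalar part of $R(X,Z)|_{V_2}$ is then uniquely determined by \eqref{B2}. Hence \emph{the mixed operators are determined by $\alpha$, and they depend on it linearly}.

Let $\cK\subset V_1^*\otimes E^*$ be the space of the forms $\alpha$ of all $R\in\R(\g)$. It is a non-zero submodule. For any non-zero submodule of $\cK$ the covectors $\xi_Z$ span $V_1^*$, so the corresponding mixed operators span a space that projects onto $\p_1$. By the list of Section \ref{secirr}, there are two groups of cases. We first assume that $n\geq3$. Then, by \eqref{pure}, the mixed operators span $\g_W$.

\smallskip
{\bf 3a.} \emph{$V_1$ is $\Hom(F,E)$, $\odot^2E$, $\wedge^2E$ with $n\geq4$, or $\wedge^2_0E$ with $\fk=\fsp(4,\Co)$.} By \eqref{moment}, up to a constant factor and modulo scalars, $R(X,Z)$ acts on $E$ as $X\xi_Z$. In the last case we use that $X\xi_Z\in\fsp(E)\oplus\Co\id$, which is the Clifford relation for $\Co^5$. Now \eqref{B2} gives
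$$X(\xi_ZZ'-\xi_{Z'}Z)\in\operatorname{span}(Z,Z')\qquad\text{for all }X\in V_1.$$
For $b\neq0$ the vectors $Xb$, $X\in V_1$, fill $E$ in the first two cases and the hyperplane $\ker b$ in the last two. This space has dimension at least $3$. Therefore $\cK$ is contained in
$$\cK_1=\{\alpha\mid \xi_ZZ'=\xi_{Z'}Z\}.$$
In the last two cases $\cK_1=0$, since a trilinear form that is symmetric in its first two arguments and skew in its last two is zero. So these cases do not occur. In the first two cases $\cK_1$ is the irreducible module $\odot^2E^*\otimes F$ or $\odot^3E^*$. For $\alpha\in\cK_1$ the operator $X\xi_Z$ satisfies \eqref{B2} without a scalar correction. Hence the mixed operators span the algebra of row 5 or row 6.

\smallskip
{\bf 3b.} \emph{$V_1$ is $\Hom(E,F)$, $\odot^2E^*$, or $\wedge^2E^*$ with $n\geq5$.} Up to a constant factor and modulo scalars, $R(X,Z)$ acts on $E$ as $\xi_ZX$. So
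\begin{equation}\label{dual}
\xi_ZXZ'-\xi_{Z'}XZ\in\operatorname{span}(Z,Z').
\end{equation}
Fix $Z\neq0$, and let $\bar\xi$ be the image of $\xi_Z$ under the projection $E\to\bar E=E/\Co Z$. Consider the elements $X$ with $XZ=0$. By \eqref{dual}, every vector of $\bar E$ is an eigenvector of $\bar\xi X$, so $\bar\xi X$ is a scalar. This scalar is zero if $X$ has a kernel on $\bar E$, and such $X$ span the space under consideration. Hence $\bar\xi=0$.

The maps $Z\mapsto\xi_Z$ with this property form a proper submodule of $V_1^*\otimes E^*$. It contains the trace part $\cK_2$, which consists in the three cases of the maps
$$\xi_Z=Z\otimes a,\qquad \xi_Z=Z\otimes a+a\otimes Z,\qquad \xi_Z=Z\otimes a-a\otimes Z,$$
with $a\in F^*$ in the first case and $a\in E$ in the others. The modules $\cK_2$ and $(V_1^*\otimes E^*)/\cK_2$ are irreducible. Thus $\cK=\cK_2$.

In the third case \eqref{dual} becomes $X(Z,Z')a\in\operatorname{span}(Z,Z')$, so $a=0$, a contradiction. In the second case put $A=\xi_ZX$. Then
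$$AZ'+\tfrac12(\tr A)Z'=X(a,Z')Z+X(Z,Z')a+X(a,Z)Z'$$
is symmetric in $Z$ and $Z'$. So the mixed operators span the algebra of row 7. In the first case \eqref{B2} shows that, up to a constant factor,
$$R(X,Z)Z'=a(XZ')Z+a(XZ)Z'.$$
Hence $\alpha$ and $\beta$ are both fixed non-zero multiples of the $\fk$-invariant form $a(XZ)$. Lemma \ref{lemEin} gives $V_2\simeq V_1^*$, which is impossible because $\dim V_1>\dim V_2$.

\smallskip
{\bf 3c.} It remains to consider $n=2$. Now $E\simeq E^*$ as $\fk$-modules, and $V_1$ is $E\otimes F$ or $\odot^2E$. In both cases
$$V_1^*\otimes E^*=\cK_1\oplus\cK_2,$$
and the two summands are irreducible and non-isomorphic. The above formulas for the mixed operators with $\alpha\in\cK_1$ or $\alpha\in\cK_2$ remain valid. For $V_1=E\otimes F$ the equality $\cK=\cK_2$ is excluded by Lemma \ref{lemEin} as before. Hence $\g_W$ contains the algebra of row 5, 6 or 7. That algebra has codimension one in $\s_1\oplus\Co\id_{V_1}\oplus\,\Co\id_{V_2}$, which contains $\g_W$ and is the algebra of row 8 or 9. The proposition is proved. $\Box$

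\section{The general case}

One more class of algebras is needed. Let $\q_a\subset\gl(U_a)$, $a=1,\dots,m$, be real algebras of graded type. The centre of $\q_a$ is $\K_a\id$, where $\K_a$ is $\Real$ or $\Co$. The space $(\oplus_aU_a)\otimes\Co$ is the sum of irreducible $\oplus_a\q_a$-modules $V_i$, $i\in I$, one for each real $\K_a$ and two for each complex $\K_a$. Accordingly, $(\oplus_a\K_a)\otimes_\Real\Co=\Co^I$. We say that
$$[\q_1,\q_1]\oplus\cdots\oplus[\q_m,\q_m]\oplus\z\ \subset\ \gl(U_1\oplus\cdots\oplus U_m)$$
is \emph{of central type} if $\z\subset\oplus_a\K_a$ is a real subspace such that
\begin{itemize}
\item $\z$ has a non-zero projection to each $\K_a$;
\item $\z\otimes\Co\subset\Co^I$ is spanned by vectors with at most two non-zero coordinates.
\end{itemize}

\begin{theorem}\label{main}
Let $\h\subset\gl(N,\Real)$ be a completely reducible subalgebra that is not irreducible. Then $\h$ is the holonomy algebra of a torsion-free connection if and only if there are decompositions
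$$\Real^N=W_1\oplus\cdots\oplus W_r,\qquad \h=\h_1\oplus\cdots\oplus\h_r,\qquad \h_\nu\subset\gl(W_\nu),$$
in which each block $\h_\nu\subset\gl(W_\nu)$ is one of the following:
\begin{itemize}
\item[{\bf a)}] an irreducible holonomy algebra, the zero algebra on a line included;
\item[{\bf b)}] an algebra from Table \ref{table} with $\K=\Real$ or $\K=\Co$;
\item[{\bf c)}] an algebra of central type.
\end{itemize}
\end{theorem}

{\bf Proof.} Here we prove that the condition is necessary. The converse is proved in Section \ref{secconstr}.

Let $V_1$ and $V_2$ be linked, and let $W=V_1\oplus V_2$. By Lemmas \ref{lemaut} and \ref{lemlink}, $\g_W$ is a direct summand of $\g$. The conjugate summands are linked too, so either $\bar W\cap W=0$ or $\bar W=W$. There are three cases.
\begin{itemize}
\item If $\bar W\cap W=0$, the real form of $\g_W\oplus\g_{\bar W}$ is $\g_W$ regarded as a real algebra. By Proposition \ref{proplink}, it is a block b) with $\K=\Co$.
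\item If $\bar V_1=V_2$, then $W$ is the complexification of an irreducible real summand. By Lemma \ref{lemaut} we get a block a).
\item Let $\bar V_1=V_1$ and $\bar V_2=V_2$. In row 1 we get a real algebra of graded type acting on a space and its dual. In the other rows the second summand has an invariant real structure, so the real form of $\s_2$ is split. In rows 5 and 8 the multiplicity space $F^*=\Hom_{\s_2}(E,V_1)$ inherits a real structure, so the real form of $\fsl(F)$ is split as well. We get a block b) with $\K=\Real$.
\end{itemize}

Now let $V_i$ be linked to no other summand. Then $\s_i\subset\g$. If $\p_i^{(1)}=0$, then $V_i+\bar V_i$ is autonomous by \eqref{B2}, and Lemma \ref{lemaut} gives a block a).

If $\p_i$ is $\fsl(V_i)$ or $\fsp(V_i)$, then $\p_i=\s_i$ is a direct summand of $\g$. Suppose that $\p_i=\csp(V_i)$, $\dim V_i\geq4$. The mixed operators are trace-free on $V_i$, so some operator $R(V_i,V_i)$ has a non-zero trace. It annihilates the other summands. Hence again $\p_i\subset\g$, and $\dim V_i=4$ by Lemma \ref{lemcsp}. The resulting real blocks are $\fsl(n,\K)$, $\fsp(2m,\K)$ and $\csp(4,\K)$, and they belong to a).

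Let $I$ be the set of the remaining indices. For $i\in I$ the algebra $\p_i$ is of graded type. Since all the other blocks split off, the projection of $\g$ to $\gl(\oplus_{i\in I}V_i)$ is a direct summand of $\g$. It has the form $\oplus_{i\in I}\s_i\oplus\z'$ with $\z'\subset\Co^I$. No coordinate vanishes on $\z'$, because $\id_{V_i}\in\p_i$. The space $\z'$ is spanned by the scalar parts of the operators $R(V_j,V_l)$. By \eqref{B1}, these have at most two non-zero coordinates. So the real form of this summand is of central type. $\Box$

\section{Construction of connections}\label{secconstr}

The holonomy algebra of a product of connections is the direct sum of the holonomy algebras. So we may treat the blocks b) and c) separately, with one exception explained below. A direct sum of algebras of central type is again of central type, so we assume that there is at most one block c).

A coframe $\theta$ and a connection form $\omega$ define a torsion-free connection if $d\theta+\omega\wedge\theta=0$. For the rows with $\K=\Co$ all data below are holomorphic, and the connection is regarded as a real one. A dot denotes the derivative in a parameter $\eps$ at $\eps=0$.

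\begin{lem}\label{lemlin}
Let $d+\omega^\eps$ be a smooth family of connections in a trivial vector bundle over a connected manifold, with $\omega^0=0$. Suppose that $\omega^\eps$ takes values in the normaliser of a linear Lie algebra $\h$, that its curvature takes values in $\h$, and that the values of $d\dot\omega$ span $\h$. Then the holonomy algebra is $\h$ for all small $\eps\neq0$.
\end{lem}

\emph{Proof.} By the Ambrose--Singer theorem, the holonomy algebra is contained in $\h$. It contains the curvature operators transported along fixed paths and divided by $\eps$. These tend to the values of $d\dot\omega$, finitely many of which span $\h$. $\Box$

\medskip

In our examples $d\dot\omega$ is polynomial. The span of its values on any open set is the sum of the spans for its homogeneous parts. Thus we can enlarge this span by adding terms of different degrees to the data.

\medskip
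{\bf Algebras of central type.} We work on $U=\oplus_aU_a$ with the constant coframe. For functions $\xi_i:U\to V_i^*$, $i\in I$, define a complex connection form by
$$\omega(X)|_{V_i}=S_{\xi_i}(X_i),$$
where $X_i$ is the $V_i$-component of $X$. It is torsion-free, and its trace on $V_i$ is $\xi_i$, viewed as a $1$-form.

Let $z\in\z\otimes\Co$ be supported in $\{i,j\}$, $i\neq j$; one of $z_i,z_j$ may be zero. For $\lambda\in V_i^*$, $\mu\in V_j^*$ and $\nu\geq1$ put $h=(\lambda\mu)^\nu$ and
$$\xi_i=z_i\,(\dim V_i)\,d_ih,\qquad \xi_j=-z_j\,(\dim V_j)\,d_jh,$$
and let the other $\xi_l$ be zero. Here $d_ih$ is the $V_i^*$-component of $dh$. The scalar part of $d\omega$ is $z\,d_jd_ih$, so $d\omega$ takes values in $\h\otimes\Co$.

Fix $\nu$, and let $z,\lambda,\mu$ vary. The values of the forms $d\omega$ span an ideal of $\h\otimes\Co$, by equivariance. The ideal projects onto $\z\otimes\Co$. It also projects onto each $\p_i$, since for $z_i\neq0$ the projection contains all $S_\lambda(X)$. Hence it is $\h\otimes\Co$. Consequently we can choose real or imaginary parts of finitely many such forms, with distinct $\nu$, so that the values of $d\omega$ for their sum $\omega$ span $\h$. Lemma \ref{lemlin} applies to $\eps\omega$.

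The exception is the case when $I$ has a single element $i$. Since the whole algebra is not irreducible, there are then other blocks. Let $M'$ be the product of the manifolds realising them. We work on $U\times M'$, take for $\mu$ a non-constant function on $M'$, and set $z_j=0$. The connection $(d+\eps\omega)\oplus\nabla'$ is torsion-free. Its holonomy algebra projects onto the block c), and loops in $\{0\}\times M'$ show that it contains the other blocks.

For $\q_a=\mathfrak{co}(n_a)$ this construction includes the conformal products of flat metrics studied in \cite{BM}.

\medskip

In the remaining cases the coordinates are $(x,y)$, one group for each summand, and $d=d_x+d_y$.

\medskip
{\bf Row 1.} The symmetric pair $(\fl,\fl_0)$ has the holonomy algebra $[\fl_{-1},\fl_1]=\fl_0$, acting on $\fl_{-1}\oplus\fl_1$.

\medskip
{\bf Row 2.} These are the Ricci-flat para-K\"ahler metrics, and we recall their construction. Let $x\in E$ and $y\in E^*$. For a function $h(x,y)$ let $J$ be the Jacobian in $x$ of the $E$-valued function $\partial h/\partial y$. If $J$ is invertible, the coframe $(dx,J^tdy)$ and the form $\omega=J^{-1}d_xJ\in\gl(E)$ define a torsion-free connection. If $\det J=1$, then $\omega\in\fsl(E)$.

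Choose operators $e_\nu\otimes\lambda_\nu$, $\nu=2,3,\dots$, with $\lambda_\nu(e_\nu)=0$ that form a basis of $\fsl(E)$. The polynomial $h_1=\sum_\nu(\lambda_\nu(x)\,y(e_\nu))^\nu$ solves the linearisation of $\det J=1$ at $h=y(x)$. By the Cauchy--Kovalevskaya theorem, $\det J=1$ has a solution, analytic in $(x,y,\eps)$, with the Cauchy data of $y(x)+\eps h_1$ on the hyperplane $x^1+y_1=0$. By uniqueness, $\dot h=h_1$. The values of $d\dot\omega$ span $\fsl(E)$, and Lemma \ref{lemlin} applies.

\medskip
{\bf Rows 3 and 4.} Let $x,y\in E=\K^n$. Suppose that $p,q$ are $E$-valued functions and $v$ is a function such that
\begin{equation}\label{pq}
J:=\frac{\partial p}{\partial x}\ \text{ is invertible},\qquad J^{-1}=e^{-v}\frac{\partial q}{\partial y}.
\end{equation}
Then
$$\theta=(dx,\ J^{-1}dy),\qquad \omega=(J^{-1}d_xJ,\ \ J^{-1}d_xJ+d_yv\cdot\id)$$
is torsion-free. Indeed, $d_xJ\wedge dx=0$, and $d_y\theta_2=-d_yv\wedge\theta_2$ for $\theta_2=e^{-v}d_yq$. The form $\omega$ takes values in $\fsl(E)\oplus\K^2$. With $\Delta=\log\det J$, the scalar part of its curvature is
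\begin{equation}\label{scalar}
\tfrac1n\,d_yd_x(\Delta,\ \Delta-nv).
\end{equation}

We solve \eqref{pq} by a version of the twistor construction of Penrose \cite{Pen}, see also \cite{Sal}. Let $\cA$ be the Banach algebra of Laurent series $\sum c_jt^j$ over $\K$ with $\sum|c_j|2^{|j|}<\infty$. Let $\cA_+$ and $\cA_-$ consist of the series with $j\geq0$ and $j\leq0$. Consider a vector field
$$\chi=\varphi(w,\tau)\,\partial_w+\psi(w,\tau)\,\tau\partial_\tau$$
on $\Co^n\times\Co^*$, where $\varphi,\psi$ are polynomials in $w,\tau,\tau^{-1}$ over $\K$. Let $\Phi_\eps$ be its flow. We solve
\begin{equation}\label{RH}
\Phi_\eps(w,te^\sigma)=(te^{\tilde\sigma}\tilde w,\ te^{\tilde\sigma})
\end{equation}
for
$$w\in y+t\cA_+^n,\quad \sigma\in t\cA_+,\quad \tilde w\in x+t^{-1}\cA_-^n,\quad \tilde\sigma\in\cA_-.$$
For $\eps=0$ there is the solution $w=t\tilde w=y+tx$, $\sigma=\tilde\sigma=0$. The linearisation of \eqref{RH} at this solution is
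$$(\delta w-t\,\delta\tilde w-(y+tx)\,\delta\tilde\sigma,\ \ \delta\sigma-\delta\tilde\sigma).$$
It is invertible because $\cA=t\cA_+\oplus\cA_-$. By the implicit function theorem, \eqref{RH} has a solution analytic in $(x,y,\eps)$ near the origin.

Put $\tau=te^\sigma$, $\tilde\tau=t^{-1}e^{-\tilde\sigma}$ and $v=\tilde\sigma(\infty)$. Define $p$ and $q$ by
$$w=y+p\tau+O(\tau^2),\qquad \tilde w=x+q\tilde\tau+O(\tilde\tau^2).$$
Let $B\,dx+C\,dy$ be the differential of $w$ at fixed $\tau$, and let $\tilde B\,dx+\tilde C\,dy$ be the differential of $\tilde w$ at fixed $\tilde\tau$. As functions of $t$, the matrices $t^{-1}B$ and $C$ are holomorphic and close to the identity for $|t|\leq1$. The same holds for $\tilde B$ and $t\tilde C$ for $|t|\geq1$, including $t=\infty$.

For $|t|=1$ the two differentials have the same kernel. It consists of the variations of $(x,y)$ that move the point \eqref{RH} along the curve parametrised by $t$. Hence
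$$C^{-1}(t^{-1}B)=(t\tilde C)^{-1}\tilde B,$$
and by Liouville's theorem both sides are independent of $t$. Their values at $0$ and $\infty$ are $\partial p/\partial x$ and $e^v(\partial q/\partial y)^{-1}$. This proves \eqref{pq}.

Three conditions on $\chi$ restrict the holonomy.
\begin{itemize}
\item[(i)] If $\psi=0$, then $\sigma=\tilde\sigma=0$, so $v=0$.

\item[(ii)] Suppose that $\operatorname{div}_w\varphi+\tau\partial_\tau\psi=m\psi$ for some $m\in\K$. Then $\Phi_\eps$ preserves $\tau^{-m}dw^1\wedge\dots\wedge dw^n\wedge d\tau/\tau$. Taking Jacobians in $(y,t)$ in \eqref{RH}, we get
$$e^{-m\sigma}(1+t\partial_t\sigma)\det C=e^{(n-m)\tilde\sigma}(1+t\partial_t\tilde\sigma)\det(t\tilde C).$$
Again both sides are independent of $t$. The values at $0$ and $\infty$ give $\Delta=(n-m)v$.

\item[(iii)] Suppose that $\psi=0$ and that $\varphi$ is Hamiltonian in $w$ for a symplectic form $\varpi$ on $E$. Then $t^{-2}B^t\varpi B=\tilde B^t\varpi\tilde B$, and in the same way $J^t\varpi J=\varpi$. So $\omega$ takes values in $\fsp(E)$.
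\end{itemize}

It remains to compute $d\dot\omega$. Let $\varphi_j$ and $\psi_j$ be the coefficients of $t^j$ in $\varphi(y+tx,t)$ and $\psi(y+tx,t)$. Differentiating \eqref{RH} in $\eps$, we find
$$\dot v=\psi_0,\qquad \dot p=\psi_0\,x-\varphi_1.$$
We use two kinds of vector fields, with $\nu\geq3$.

The field $\chi=\tau^{-1}\lambda(w)^\nu e$, where $e\in E$, $\lambda\in E^*$ and $\lambda(e)=0$, satisfies (i), and (ii) for every $m$. Here $\dot p=-\binom\nu2\lambda(x)^2\lambda(y)^{\nu-2}e$. So the values of $d\dot\omega$ are the multiples of $e\otimes\lambda$, acting on both summands. A sum $\chi_0$ of such fields with distinct $\nu$ gives all of $\fsl(E)$. If we take only $\lambda=\varpi(e,\cdot)$, then (iii) holds and we get $\fsp(E)$. This realises row 3 and row 4 with $\z=0$.

The field $\chi=\tau^{-1}(w^1)^{\nu-1}(c\,w^1\partial_{w^1}+c'\tau\partial_\tau)$ gives
$$\dot v=c'h,\qquad \dot\Delta=((n+1)c'-\nu c)h,\qquad h=(\nu-1)\,x^1(y^1)^{\nu-2},$$
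and $d_yd_xh\neq0$. We add such a field, with a new $\nu$, to $\chi_0$.
For $c'=1$ and $\nu c=m+1$ the sum satisfies (ii), and by \eqref{scalar} we obtain $\z=\K(n-m,-m)$. These are all the lines in $\K^2$ except $\K(1,1)$.
For $c'=0$ and $c=1$ the sum satisfies (i), and we obtain $\z=\K(1,1)$. Adding one field of each of these two sorts, we obtain $\z=\K^2$.

\medskip
{\bf Rows 5, 6, 8 and 9.} Let $x\in\Hom(F,E)$ and $y\in E$, and let $f:E\to\Hom(E,F)$ be a polynomial map. For rows 6 and 9 take $F=E^*$, and let $x$ and $f$ be symmetric. Put
\begin{equation}\label{graded}
a=\id_E-\eps xf(y),\quad \xi=\eps fa^{-1},\quad \omega_E=dx\,\xi,\quad \omega_F=-\xi\,dx,
\end{equation}
and $\theta=(dx,\ a\,dy)$. The pair $(\omega_E,\omega_F)$ takes values in the algebra of row 5 or row 6. The torsion on the first summand vanishes, since $X\xi X'+X'\xi X$ is symmetric in $X$ and $X'$. On the second summand $\omega_E=-d_xa\,a^{-1}$, so
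$$d(a\,dy)+\omega_E\wedge a\,dy=-\eps\,x\,df\wedge dy.$$
Moreover,
\begin{equation}\label{lincurv}
d\dot\omega(Z,X)=(X\,\partial_Zf,\ -\partial_Zf\,X).
\end{equation}
Choose a basis $u_\nu\otimes\lambda_\nu$, $\nu=1,2,\dots$, of $\Hom(E,F)$, or a basis of $\odot^2E^*$ with $u_\nu=\lambda_\nu$. Set
$$f=\sum_\nu\lambda_\nu(y)^\nu\,u_\nu\otimes\lambda_\nu.$$
Then $df\wedge dy=0$, and the values \eqref{lincurv} span the algebra. This realises rows 5 and 6.

Let now $\dim E=2$. Add to $f$ a homogeneous term of higher degree with $df\wedge dy\neq0$. There is a unique form $\eta=\eta_1dy^1+\eta_2dy^2$ such that
$$\eta\wedge a\,dy=\eps\,x\,df\wedge dy.$$
Adding $\eta\cdot\id$ to the connection form on the second summand removes the torsion. The new term of $f$ gives $d_x\dot\eta\neq0$. So the span of the values of $d\dot\omega$ grows by the identity of the second summand. This realises rows 8 and 9.

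\medskip
{\bf Row 7.} We use \eqref{graded} in the symmetric case, but now $y\in F=E^*$ and $f=y\otimes y$. Put
$$b=\id_F-\eps fx,\qquad s=\det b=1-\eps\,x(y,y).$$
Then $\omega_F=b^{-1}d_xb$ and $\tr\omega_F=d_x\log s$. Take $\theta=(dx,\theta_2)$, where
$$\theta_2=s^{-1/2}b^{-1}dy=d_y(s^{-1/2}y).$$
The second expression gives $d_y\theta_2=0$, and the first one gives
$$d\theta_2+\big(\omega_F+\tfrac12\tr\omega_F\big)\wedge\theta_2=0.$$
We get a torsion-free connection with values in $\gl(F)$, acting on $\odot^2F^*\oplus(F\otimes(\det F)^{1/2})$. The derivatives $\partial_Zf=Z\otimes y+y\otimes Z$ span $\odot^2F$. By \eqref{lincurv} and Lemma \ref{lemlin}, the holonomy algebra is $\gl(F)$.

This completes the proof of Theorem \ref{main}. $\Box$

\section{Semi-simple algebras and other examples}

Every representation of a semi-simple Lie algebra is completely reducible. An algebra of central type has a non-zero centre, and so has every algebra of Table \ref{table} outside rows 2, 3 and 4. Theorem \ref{main} therefore gives the following.

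\begin{cor}
A semi-simple subalgebra of $\gl(N,\Real)$ is the holonomy algebra of a torsion-free connection if and only if it is a direct sum of blocks, each of which is the zero algebra on a line, a semi-simple irreducible holonomy algebra, or one of
\begin{center}
$\fsl(E)$ on $E\oplus E$,\qquad $\fsl(E)$ on $E\oplus E^*$,\qquad $\fsp(E)$ on $E\oplus E$,
\end{center}
where $E$ is a real or complex vector space.
\end{cor}

At the other extreme, let $N\geq2$ and let $\h$ consist of real diagonal matrices. Then $\h$ is a holonomy algebra if and only if it is spanned by matrices of rank at most two.

Rows 5--9 first appear in dimension five. Let $\fsl(2,\Real)$ act irreducibly on both summands of $\Real^3\oplus\Real^2$, and let $\z\subset\Real^2$ act by scalars. Then $\fsl(2,\Real)\oplus\z$ is a holonomy algebra exactly when $\z$ is $\Real(2,1)$, $\Real(-1,1)$ or $\Real^2$.

\section{Final remarks}

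Rows 1--4 also have real forms in which the conjugation interchanges the two summands. These forms are irreducible, so they fall under case a) of Theorem \ref{main}. Among them are the holonomy algebras of pseudo-K\"ahler, hyper-K\"ahler and hypercomplex manifolds, and the algebra $\fsl(m,\mathbb{H})\oplus\mathfrak{u}(1)$ studied by Hitchin \cite{Hit}. Rows 5--9 have no such forms, because their summands have different dimensions.

The theorem concerns holonomy algebras, that is, the identity components of the holonomy groups. It says nothing about completeness or compactness of the manifolds. It also leaves aside the representations that are not completely reducible. For those the splitting of the Bianchi identity into \eqref{B1} and \eqref{B2} is no longer available.

\end{document}
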